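\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Minimal submanifolds of least volume]{Minimal submanifolds of least volume in rectangular tori and in products of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a closed $k$-dimensional minimal submanifold of a rectangular flat torus has at least the volume of the smallest coordinate $k$-torus. More generally, we bound the volume from below in every product of circles and compact irreducible symmetric spaces, in all dimensions and codimensions, and we characterize the case of equality.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem about a compact Riemannian manifold is to find the least volume of a closed $k$-dimensional minimal submanifold. For the round sphere, the answer is classical:

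\begin{theorem}[cf. \cite{Allard}, \cite{Almgren}]
\label{sphere}
No closed $k$-dimensional minimal submanifold of $S^n$ has smaller volume than a great $k$-sphere.
\end{theorem}

Brendle \cite{Brendle} proved the corresponding statement for free boundary minimal submanifolds of the ball. His idea is to start from the gradient of the Green's function of the expected minimizer, and to extend it to an ambient vector field whose divergence along every $k$-plane satisfies a one-sided bound. This method has since been applied to several problems in balls of constant curvature; see \cite{Brendle-Hung}, \cite{Freidin-McGrath}, \cite{Naff-Zhu}.

Here we consider symmetric spaces of higher rank. The simplest example is the torus $\mathbb{R}^n/\mathbb{Z}^n$, where the expected answer is $1$. This value follows by projection if $\Sigma$ is homologically nontrivial, and it can be deduced from Hadwiger's isoperimetric inequality \cite{Hadwiger} if $\Sigma$ is an embedded hypersurface. In general, the standard tools lose at least an exponential factor. The monotonicity formula gives $|\Sigma| \geq 2^{-k} \, |B^k|$. The Heintze--Karcher argument \cite{Heintze-Karcher}, combined with Ball's bound for sections of the cube \cite{Ball}, gives $|\Sigma| \geq 2^{-k/2}$.

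Throughout, a closed minimal submanifold $\Sigma$ may be any nonzero stationary integral varifold of dimension $k$, where $1 \leq k \leq n-1$. We write $|\Sigma|$ for its mass and $\Theta(y)$ for its density at $y$. For a smooth immersion, $\Theta(y)$ is the number of preimages of $y$. Our first result solves the problem for all rectangular tori:

\begin{theorem}
\label{torus}
Let $0 < a_1 \leq \dots \leq a_n$, and let $\Sigma$ be a closed $k$-dimensional minimal submanifold of $T = \prod_{i=1}^n \mathbb{R}/a_i\mathbb{Z}$. Then
\[|\Sigma| \geq \Theta(y) \, a_1 \cdots a_k\]
for every $y \in T$. In particular, the least volume of such a submanifold is $a_1 \cdots a_k$.
\end{theorem}

\begin{corollary}
A minimal immersion of a closed $k$-manifold into $T$ with volume less than $2 \, a_1 \cdots a_k$ is an embedding.
\end{corollary}

If we give up the factor $\Theta(y)$, the circles can be replaced by irreducible symmetric spaces, such as spheres, projective spaces, or compact simple Lie groups:

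\begin{theorem}
\label{product}
Let $M = M_1 \times \dots \times M_r$ be a Riemannian product in which each factor is a circle or an irreducible symmetric space of compact type. Put $n_i = \dim M_i$ and $n = \dim M$. Let $a_1 \leq \dots \leq a_n$ be the list in which each number $|M_i|^{1/n_i}$ is entered $n_i$ times. Then every closed $k$-dimensional minimal submanifold $\Sigma$ of $M$ satisfies
\[|\Sigma| \geq a_1 \cdots a_k.\]
Equality is possible only if $\Sigma$ is a slice of multiplicity one, that is, the product of some of the factors with a point in each of the others.
\end{theorem}

If the factors are ordered by increasing $|M_i|^{1/n_i}$, then the bound is attained for each $k = n_1 + \dots + n_j$. The theorem also shows that the only minimizers in Theorem \ref{torus} are coordinate tori. When all the factors agree, it takes the following form:

\begin{corollary}
\label{power}
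Let $M = M_0^r$, where $r \geq 1$ and $M_0$ is a circle or an irreducible symmetric space of compact type. Then every closed $k$-dimensional minimal submanifold of $M$ satisfies
\[|\Sigma|^{1/k} \geq |M|^{1/n}.\]
If $k$ is a multiple of $\dim M_0$, the minimal submanifolds of least volume are exactly the slices.
\end{corollary}

The closest earlier results are the waist inequalities of Klartag \cite{Klartag} for cubes and of Akopyan, Hubard, and Karasev \cite{AHK} for tori. These estimate the largest member of a family which sweeps out the space, and give no bound for an individual minimal submanifold. Conversely, by Almgren's theory \cite{Almgren}, a lower bound for all stationary integral varifolds is a lower bound for the min-max width; this route is discussed in \cite{Memarian} and \cite{Zhu}. To our knowledge, the least volume was not known even for $\mathbb{R}^n/\mathbb{Z}^n$ with $2 \leq k \leq n-2$.

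We do not determine the least volume when no slice attains the bound in Theorem \ref{product}, as happens when $M$ is irreducible. Nor do we determine it for general flat tori, or for the free boundary problem in the cube.

To prove Theorem \ref{torus}, we follow Brendle's scheme and extend the gradient of the Green's function of the smallest coordinate torus to all of $T$. The extension is built from the heat kernel, as in the monotonicity formulas of Huisken \cite{Huisken} and Hamilton \cite{Hamilton}. Their normalizing factor $t^{(n-k)/2}$ loses all information as $t \to \infty$. An inequality of Regev and Stephens-Davidowitz \cite{Regev} allows us to replace it by the optimal one. For Theorem \ref{product} we have no such pointwise inequality. Instead, we spread the pole of the vector field over $\Sigma$, and bound its divergence by means of Killing fields. The way entropy and Fisher information enter this argument goes back to Stam \cite{Stam}; see also \cite{Carlen-Lieb-Loss}.

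\section{Proof of Theorem \ref{torus}}

We may assume that $y=0$. The heat kernel of the circle of length $a$ is
\[\theta_a(t,s) = \frac{1}{\sqrt{4\pi t}} \sum_{j \in \mathbb{Z}} e^{-\frac{(s+ja)^2}{4t}} = \frac{1}{a} \sum_{j \in \mathbb{Z}} e^{-\frac{4\pi^2 j^2 t}{a^2}} \cos \frac{2\pi js}{a}.\]
For $x \in T$ and $t,\varepsilon>0$, we put
\[K(t,x) = \frac{\prod_{i=1}^n \theta_{a_i}(t,x_i)}{\prod_{i=k+1}^n \theta_{a_i}(t,0)}, \qquad W_\varepsilon(x) = \int_\varepsilon^\infty \nabla K(t,x) \, dt.\]
As $t \to \infty$, the function $K(t,\cdot)$ converges to $(a_1 \cdots a_k)^{-1}$ exponentially fast, together with all its derivatives. Hence $W_\varepsilon$ is a smooth vector field on $T$. On the torus $\{x_{k+1}=\dots=x_n=0\}$, it converges away from the origin to the gradient of the Green's function as $\varepsilon \to 0$.

Since $\theta_a$ is even in $s$ and solves the heat equation, we can write
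\[m_a(t) := -\partial_t \log \theta_a(t,0) = -\partial_s^2 \log \theta_a(t,0).\]
The next lemma is the one-dimensional case of an inequality in \cite{Regev}. We include the argument given there.

\begin{lemma}
\label{hessian}
For all $s$, we have $\partial_s^2 \log \theta_a(t,s) \geq -m_a(t)$.
\end{lemma}

\textbf{Proof.}
Let $g(s) = \sum_j e^{-(s+ja)^2/4t}$ and $b(s) = \sum_j e^{-(s+ja)^2/2t}$, and let $v(s) = (b(s),b(s+\frac{a}{2})) \in \mathbb{R}^2$. Observe that
\[(s+h+ja)^2+(s-h+la)^2 = 2 \Big ( s+\frac{j+l}{2} \, a \Big )^2 + 2 \Big ( h+\frac{j-l}{2} \, a \Big )^2.\]
The pair $(j+l,j-l)$ runs through all pairs of integers of equal parity, so $g(s+h) \, g(s-h) = \langle v(s),v(h) \rangle$. In particular, $|v(s)|^2 = g(2s) \, g(0)$. We apply the Cauchy--Schwarz inequality with $s+h=x$ and $s-h=\delta$, and find
\[g(x)^2 \, g(\delta)^2 \leq g(x+\delta) \, g(x-\delta) \, g(0)^2.\]
Taking logarithms and expanding to second order in $\delta$ gives $(\log g)''(0) \leq (\log g)''(x)$. \\

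\begin{lemma}
\label{order}
For fixed $t$, the number $m_a(t)$ is increasing in $a$.
\end{lemma}

\textbf{Proof.}
Let $\beta = 4\pi^2 t/a^2$, and let $\mathbb{E}$ denote the average over $j \in \mathbb{Z}$ with weights proportional to $e^{-\beta j^2}$. Then $t \, m_a(t) = \varphi(\beta)$, where $\varphi(\beta) = \beta \, \mathbb{E} j^2$. We must show that $\varphi$ is decreasing. Logarithmic differentiation of the identity $\sum_j e^{-\beta j^2} = \sqrt{\pi/\beta} \, \sum_j e^{-\pi^2 j^2/\beta}$ gives
\[\varphi(\beta) + \varphi(\pi^2/\beta) = \frac{1}{2}.\]
Thus $\varphi \leq \frac{1}{2}$, and it suffices to consider $\beta \geq \pi$. In this range, the inequality $j^4 \geq j^2$ yields
\[\varphi'(\beta) = \mathbb{E} j^2 - \beta \, \big ( \mathbb{E} j^4 - (\mathbb{E} j^2)^2 \big ) \leq (1-\beta+\varphi(\beta)) \, \mathbb{E} j^2 < 0.\]
This proves the lemma. \\

Given a tangent $k$-plane $P$, we write $\dv_P W$ for the trace of $DW$ over $P$, and $N$ for the orthogonal projection onto $P^\perp$.

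\begin{lemma}
\label{div.torus}
For every $x \in T$ and every $k$-plane $P$,
\[\dv_P W_\varepsilon(x) \leq \frac{1}{a_1 \cdots a_k} - K(\varepsilon,x).\]
\end{lemma}

\textbf{Proof.}
The diagonal entries of $N$ lie in $[0,1]$ and add up to $n-k$. By Lemmas \ref{hessian} and \ref{order},
\begin{align*}
\frac{\tr (N \, D^2 K)}{K}
&= \sum_{i=1}^n N_{ii} \, \partial_s^2 \log \theta_{a_i}(t,x_i) + |N \, \nabla \log K|^2 \\
&\geq -\sum_{i=1}^n N_{ii} \, m_{a_i}(t) \geq -\sum_{i=k+1}^n m_{a_i}(t).
\end{align*}
Therefore,
\[\dv_P \nabla K = \Delta K - \tr (N \, D^2 K) \leq \Delta K + K \sum_{i=k+1}^n m_{a_i}(t) = \partial_t K.\]
The assertion follows by integrating over $t \in [\varepsilon,\infty)$. \\

\begin{lemma}
\label{pole.torus}
We have $\liminf_{\varepsilon \to 0} \int_\Sigma K(\varepsilon,\cdot) \geq \Theta(0)$.
\end{lemma}

\textbf{Proof.}
Let $d$ be the distance from the origin. Since $\sqrt{4\pi\varepsilon} \, \theta_a(\varepsilon,0) \to 1$, we have $K(\varepsilon,\cdot) \geq (1-o(1)) \, (4\pi\varepsilon)^{-k/2} \, e^{-d^2/4\varepsilon}$ uniformly on $T$. Moreover,
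\[\int_\Sigma \frac{e^{-d^2/4\varepsilon}}{(4\pi\varepsilon)^{k/2}} = \int_0^\infty \frac{|\Sigma \cap B_{\rho\sqrt{\varepsilon}}(0)|}{(4\pi\varepsilon)^{k/2}} \, \frac{\rho}{2} \, e^{-\rho^2/4} \, d\rho.\]
By dominated convergence, the right hand side tends to $\Theta(0)$. \\

Since $\Sigma$ is minimal, Lemma \ref{div.torus} gives
\[0 = \int_\Sigma \dv_\Sigma W_\varepsilon \leq \frac{|\Sigma|}{a_1 \cdots a_k} - \int_\Sigma K(\varepsilon,\cdot).\]
Theorem \ref{torus} now follows from Lemma \ref{pole.torus} by letting $\varepsilon \to 0$.

\section{Proof of Theorem \ref{product}}

Let $p_t(x,y) = \prod_{i=1}^r p_t^i(x_i,y_i)$ be the heat kernel of $M$. Let $\mu$ be the volume measure of $\Sigma$, divided by $|\Sigma|$. For $t>0$, we put
\[u_t(x) = \int p_t(x,y) \, d\mu(y), \qquad f_t(y) = \int_M p_t(x,y) \, \log u_t(x) \, dx.\]
The function $u_t$ is a positive solution of the heat equation with integral $1$. The vector field in this section is
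\[W_t = \nabla f_t.\]
We shall compare the entropies
\[E(t) = \int_M u_t \log u_t, \qquad h_i(t) = \int_{M_i} p_t^i(\cdot,y_i) \, \log p_t^i(\cdot,y_i).\]
By homogeneity, $h_i(t)$ does not depend on $y_i$. The heat equation gives
\[J(t) := \int_M \frac{|\nabla u_t|^2}{u_t} = -E'(t), \qquad I_i(t) := \int_{M_i} \frac{|\nabla p_t^i(\cdot,y_i)|^2}{p_t^i(\cdot,y_i)} = -h_i'(t).\]

We need some standard facts about symmetric spaces (see \cite{Helgason}). The curvature operator of $M$ is parallel and nonnegative. Fix $y \in M$. For each $v \in T_y M$, there is a unique Killing field $X_v$ with $X_v(y) = v$ and $DX_v(y) = 0$, and it depends linearly on $v$. Along a geodesic issuing from $y$, it is a Jacobi field. Solving the Jacobi equation, we obtain
\begin{equation}
\label{killing}
|X_v(\exp_y w)| = \big | \cos \big ( \sqrt{R_w} \big ) \, v \big | \leq |v|,
\end{equation}
where $R_w = R(\cdot,w)w$ is the Jacobi operator.

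Given a $k$-plane $P \subset T_y M$, let $q_i(P) \in [0,n_i]$ be the trace of $N$ over the subspace $T_{y_i} M_i$. Note that $\sum_i q_i(P) = n-k$. We also put
\[\sigma(x) = \nabla_y \log p_t(x,y) \in T_y M, \qquad Z(x) = X_{N\sigma(x)}(x) \in T_x M.\]

\begin{lemma}
\label{fisher}
We have
\[\int_M p_t(x,y) \, |N\sigma(x)|^2 \, dx = \sum_{i=1}^r \frac{q_i(P)}{n_i} \, I_i(t).\]
\end{lemma}

\textbf{Proof.}
Consider the symmetric tensor $S = \int_M p_t \, \sigma \otimes \sigma \, dx$ on $T_y M$. The component $\sigma_i$ of $\sigma$ along $M_i$ depends only on $x_i$, and
\[\int_{M_i} p_t^i \, \sigma_i \, dx_i = \nabla_{y_i} \int_{M_i} p_t^i \, dx_i = 0.\]
Hence $S$ is block diagonal. Its $i$-th block is invariant under the isotropy group of $M_i$, which acts irreducibly. This block is therefore a multiple of the identity. Its trace $\int_{M_i} |\nabla_{y_i} p_t^i|^2/p_t^i \, dx_i$ is independent of $y_i$. Averaging over $y_i$ and using the symmetry of the heat kernel, we see that this trace equals $I_i(t)$. The integral in the lemma is $\tr(NS)$, so the assertion follows. \\

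\begin{lemma}
\label{div.product}
For every $y \in M$ and every $k$-plane $P \subset T_y M$,
\[\dv_P W_t(y) \leq \Delta f_t(y) + \frac{1}{2} \int_M p_t(\cdot,y) \, |\nabla \log u_t|^2 + \frac{1}{2} \sum_{i=1}^r \frac{q_i(P)}{n_i} \, I_i(t).\]
In the case of equality, $Z = -\nabla \log u_t$ and $|Z| = |N\sigma|$ everywhere on $M$.
\end{lemma}

\textbf{Proof.}
Let $v \in T_y M$. The heat kernel is invariant under isometries. Therefore $X_v$ commutes with the heat semigroup, and the derivative of $p_t(\cdot,y)$ along $X_v$ is $-p_t(\cdot,y) \, \langle \sigma,v \rangle$. Since $DX_v(y) = 0$ and $X_v$ is divergence free,
\begin{align*}
D^2 f_t(y)(v,v) = (X_v X_v f_t)(y)
&= \int_M p_t(\cdot,y) \, X_v X_v \log u_t \\
&= \int_M p_t(\cdot,y) \, \langle \sigma,v \rangle \, X_v \log u_t.
\end{align*}
Summing over an orthonormal basis of $P^\perp$ gives
\[\dv_P W_t(y) = \Delta f_t(y) - \int_M p_t(\cdot,y) \, \langle Z,\nabla \log u_t \rangle.\]
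By (\ref{killing}),
\[-2 \, \langle Z,\nabla \log u_t \rangle \leq |\nabla \log u_t|^2 + |Z|^2 \leq |\nabla \log u_t|^2 + |N\sigma|^2.\]
Both assertions now follow from Lemma \ref{fisher}. \\

\begin{lemma}
\label{pole.product}
As $t \to 0$, we have $h_i(t) = -\frac{n_i}{2} \log(4\pi e t) + o(1)$ and
\[E(t) \geq -\frac{n-k}{2} \, \log(4\pi e t) - \log |\Sigma| - o(1).\]
\end{lemma}

\textbf{Proof.}
We use two standard properties of the heat kernel of a compact manifold (see \cite{Chavel}, \cite{Li-Yau}). First, for $0 < t \leq 1$,
\begin{equation}
\label{gaussian}
C^{-1} \, e^{-C d(x,y)^2/t} \leq t^{n/2} \, p_t(x,y) \leq C \, e^{-d(x,y)^2/(Ct)}.
\end{equation}
Second, as $t \to 0$,
\begin{equation}
\label{blow.up}
(4\pi t)^{n/2} \, p_t \big ( \exp_y(\sqrt{t} \, z),\exp_y(\sqrt{t} \, w) \big ) \to e^{-|z-w|^2/4}
\end{equation}
locally uniformly in $z$ and $w$. The same holds on each factor. After the substitution $x_i = \exp_{y_i}(\sqrt{t} \, z)$, dominated convergence shows that $h_i(t) + \frac{n_i}{2} \log(4\pi t) \to -\frac{n_i}{2}$.

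Next, let $U_t = (4\pi t)^{(n-k)/2} \, |\Sigma| \, u_t$. Then
\begin{equation}
\label{entropy}
E(t) + \frac{n-k}{2} \log(4\pi t) + \log |\Sigma| = \iint p_t(x,y) \, \log U_t(x) \, dx \, d\mu(y).
\end{equation}
For $y$ in the support of $\Sigma$, the monotonicity formula \cite{Allard} gives $|\Sigma \cap B_{\sqrt{t}}(y)| \geq C^{-1} \, t^{k/2}$. Together with (\ref{gaussian}), this implies
\[\log U_t(x) \geq -C \, \Big ( 1 + \frac{d(x,y)^2}{t} \Big ).\]
We substitute $x = \exp_y(\sqrt{t} \, z)$ in (\ref{entropy}), on the complement of the cut locus of $y$. The resulting integrand is bounded below by $-C \, (1+|z|^2) \, e^{-|z|^2/C}$, uniformly in $t$ and $y$.

At $\mu$-almost every $y$, the varifold $\Sigma$ has an approximate tangent plane with multiplicity at least $1$. At such a point, (\ref{blow.up}) gives
\[\liminf_{t \to 0} U_t \big ( \exp_y(\sqrt{t} \, z) \big ) \geq (4\pi)^{-k/2} \int_{T_y \Sigma} e^{-|z-w|^2/4} \, dw = e^{-|Nz|^2/4}.\]
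By Fatou's lemma, the lower limit of (\ref{entropy}) is at least
\[-\iint (4\pi)^{-n/2} \, e^{-|z|^2/4} \, \frac{|Nz|^2}{4} \, dz \, d\mu(y) = -\frac{n-k}{2}.\]
This proves the lemma. \\

We can now prove the inequality in Theorem \ref{product}. Put
\[\bar{q}_i = \int q_i(T_y \Sigma) \, d\mu(y), \qquad k_i = n_i - \bar{q}_i.\]
These numbers do not depend on $t$, and they satisfy $0 \leq k_i \leq n_i$ and $\sum_i k_i = k$. By the definition of $u_t$,
\[\int \Delta f_t \, d\mu = \int_M \Delta u_t \, \log u_t = -J(t)\]
and
\[\iint p_t(x,y) \, |\nabla \log u_t(x)|^2 \, dx \, d\mu(y) = J(t).\]
Since $\Sigma$ is minimal, Lemma \ref{div.product} gives
\begin{equation}
\label{first.variation}
0 = \int \dv_\Sigma W_t \, d\mu \leq -\frac{1}{2} \, J(t) + \frac{1}{2} \sum_{i=1}^r \frac{\bar{q}_i}{n_i} \, I_i(t) = \frac{1}{2} \, G'(t),
\end{equation}
where
\[G(t) = E(t) - \sum_{i=1}^r \frac{\bar{q}_i}{n_i} \, h_i(t).\]
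Thus $G$ is nondecreasing. Since $\sum_i \bar{q}_i = n-k$, Lemma \ref{pole.product} shows that $\lim_{t \to 0} G(t) \geq -\log |\Sigma|$. As $t \to \infty$, we have $E(t) \to -\log |M|$ and $h_i(t) \to -\log |M_i|$, so $G(t) \to -\sum_i \frac{k_i}{n_i} \log |M_i|$. It follows that
\begin{equation}
\label{conclusion}
|\Sigma| \geq \prod_{i=1}^r |M_i|^{k_i/n_i} \geq a_1 \cdots a_k.
\end{equation}

Finally, assume that $|\Sigma| = a_1 \cdots a_k$. Then $G$ is constant, and equality holds in (\ref{first.variation}). We take $t=1$ and write $u = u_1$. By Lemma \ref{div.product}, for $\mu$-almost every $y$ and for $P = T_y \Sigma$, we have
\begin{equation}
\label{equality}
Z = -\nabla \log u, \qquad |Z| = |N\sigma| \qquad \text{on } M.
\end{equation}
Fix such a point $y$. We claim that $P$ is the sum of some of the spaces $T_{y_i} M_i$.

The heat kernel is symmetric and is constant on the diagonal, so $\sigma(y) = 0$. Write $\sigma(\exp_y w) = Aw + O(|w|^2)$. By isotropy invariance, $A$ acts on each $T_{y_i} M_i$ as a scalar. The eigenfunction expansion of $p^i_1$ shows that this scalar is positive. Differentiating the first identity in (\ref{equality}) at $y$ gives $NA = -D^2 \log u(y)$. This is symmetric, so $NA = AN$. Next, we expand the square of the second identity to fourth order in $w$, using (\ref{killing}). The result is
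\[\langle R_w ANw,ANw \rangle = 0 \qquad \text{for all } w \in T_y M.\]
The left hand side is a sum of nonnegative terms, one for each factor, so we may drop $A$. Taking $w = e+\nu$ with $e \in P$ and $\nu \in P^\perp$ gives $\langle R(\nu,e)e,\nu \rangle = 0$. Since the curvature operator is nonnegative, $R(e,\nu) = 0$. The first Bianchi identity now gives $R(e,e')\nu = 0$ and $R(\nu,\nu')e = 0$ for $e,e' \in P$ and $\nu,\nu' \in P^\perp$. Hence $P$ is invariant under all curvature endomorphisms.

If $M_i$ is not a circle, its curvature endomorphisms act irreducibly on $T_{y_i} M_i$ and annihilate the other factors. Consequently, $T_{y_i} M_i$ is either contained in $P$ or orthogonal to $P$. If $M_i$ and $M_j$ are distinct circle factors, the first identity in (\ref{equality}) gives
\[N_{ij} \, \sigma_j'(x_j) = -\partial_i \partial_j \log u = N_{ij} \, \sigma_i'(x_i)\]
for all $x_i$ and $x_j$. The function $\sigma_i$ is periodic and nonconstant, so $\sigma_i'$ is nonconstant. Hence $N_{ij} = 0$, and the claim is proved.

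We may therefore write $M = M' \times M''$, where $M'$ is the product of the factors tangent to $P$. By (\ref{equality}), the factors of $M''$ are exactly those on which $u$ depends. So the splitting is the same for almost every $y$, and equality in (\ref{conclusion}) means that $|\Sigma| = |M'|$. The function $u$ is invariant under the isometries of $M'$. Since the heat semigroup is injective on measures, so is $\mu$. Thus the volume measure of $\Sigma$ is the product of the volume measure of $M'$ with a probability measure $\lambda$ on $M''$. Its density at $(y',y'')$ is $\lambda(\{y''\})$. As the density is at least $1$ on the support, $\lambda$ is a Dirac mass, and $\Sigma$ is a slice of multiplicity one.

\begin{thebibliography}{99}
\bibitem{AHK}
A.~Akopyan, A.~Hubard, and R.~Karasev, \textit{Lower and upper bounds for the waists of different spaces,} arXiv:1612.06926

\bibitem{Allard}
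W.~Allard, \textit{On the first variation of a varifold,} Ann. of Math. 95, 417--491 (1972)

\bibitem{Almgren}
F.~Almgren, \textit{The theory of varifolds,} mimeographed notes, Princeton (1965)

\bibitem{Ball}
K.~Ball, \textit{Volumes of sections of cubes and related problems,} Lecture Notes in Math. 1376, 251--260, Springer (1989)

\bibitem{Brendle}
S.~Brendle, \textit{A sharp bound for the area of minimal surfaces in the unit ball,} Geom. Funct. Anal. 22, 621--626 (2012)

\bibitem{Brendle-Hung}
S.~Brendle and P.K.~Hung, \textit{Area bounds for minimal surfaces that pass through a prescribed point in a ball,} Geom. Funct. Anal. 27, 235--239 (2017)

\bibitem{Carlen-Lieb-Loss}
E.~Carlen, E.~Lieb, and M.~Loss, \textit{A sharp analog of Young's inequality on $S^N$ and related entropy inequalities,} J. Geom. Anal. 14, 487--520 (2004)

\bibitem{Chavel}
I.~Chavel, \textit{Eigenvalues in Riemannian Geometry,} Academic Press (1984)

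\bibitem{Freidin-McGrath}
B.~Freidin and P.~McGrath, \textit{Area bounds for free boundary minimal surfaces in a geodesic ball in the sphere,} arXiv:1810.05046

\bibitem{Hadwiger}
H.~Hadwiger, \textit{Gitterperiodische Punktmengen und Isoperimetrie,} Monatsh. Math. 76, 410--418 (1972)

\bibitem{Hamilton}
R.~Hamilton, \textit{Monotonicity formulas for parabolic flows on manifolds,} Comm. Anal. Geom. 1, 127--137 (1993)

\bibitem{Heintze-Karcher}
E.~Heintze and H.~Karcher, \textit{A general comparison theorem with applications to volume estimates for submanifolds,} Ann. Sci. \'Ecole Norm. Sup. 11, 451--470 (1978)

\bibitem{Helgason}
S.~Helgason, \textit{Differential Geometry, Lie Groups, and Symmetric Spaces,} Academic Press (1978)

\bibitem{Huisken}
G.~Huisken, \textit{Asymptotic behavior for singularities of the mean curvature flow,} J. Diff. Geom. 31, 285--299 (1990)

\bibitem{Klartag}
B.~Klartag, \textit{Convex geometry and waist inequalities,} Geom. Funct. Anal. 27, 130--164 (2017)

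\bibitem{Li-Yau}
P.~Li and S.T.~Yau, \textit{On the parabolic kernel of the Schr\"odinger operator,} Acta Math. 156, 153--201 (1986)

\bibitem{Memarian}
Y.~Memarian, \textit{A note on the geometry of positively-curved Riemannian manifolds,} arXiv:1312.0792

\bibitem{Naff-Zhu}
K.~Naff and J.J.~Zhu, \textit{The prescribed point area estimate for minimal submanifolds in constant curvature,} arXiv:2206.08302

\bibitem{Regev}
O.~Regev and N.~Stephens-Davidowitz, \textit{An inequality for Gaussians on lattices,} SIAM J. Discrete Math. 31, 749--757 (2017)

\bibitem{Stam}
A.J.~Stam, \textit{Some inequalities satisfied by the quantities of information of Fisher and Shannon,} Information and Control 2, 101--112 (1959)

\bibitem{Zhu}
J.J.~Zhu, \textit{Widths of balls and free boundary minimal submanifolds,} arXiv:2203.10031
\end{thebibliography}

\end{document}
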